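# A dimension-free converse to iterated Borsuk–Ulam theorems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Borsuk–Ulam theorems can be iterated as long as only one prime is involved. In $\mathbb R^d$ they give partitions into any prime power number of convex parts on which $d-1$ prescribed continuous functions agree. We prove a converse in which the dimension plays no role. For every $N$ there is a number $C(N)$ such that, in every dimension, some $C(N)$ continuous set functions can agree on the parts of a partition, each part cut out by at most $N$ hyperplanes, only if the number of parts is a prime power. The parts need not be convex or connected. Hence the number of functions that convex partitions into $m$ parts can always equalize is $d-1$ if $m$ is a prime power, and is bounded independently of $d$ otherwise.

The main tool is a splitting theorem for products of zero sets of equivariant maps at different primes.

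## 1 Introduction

Let $\varphi$ be a continuous map from the convex bodies in $\mathbb R^d$ to $\mathbb R^{d-1}$. By the Borsuk–Ulam theorem, some central hyperplane cuts a ball into two halves with the same value of $\varphi$. Each additional dimension thus pays for one additional coincidence.

To obtain more parts, one repeats the argument inside each half. The common value found there is a multi-valued function of the half, so one needs a Borsuk–Ulam theorem whose input and output are correspondences of the same kind. The parameterized theorem of Schick, Simon, Spież and Toruńczyk [SSST, Theorem 2.4] is such a statement, with coefficients $\mathbb Z/2$. Repeated halving leads to $2^s$ parts, as in Gromov's work [Gr]. For every prime power $m$, Karasev, Hubard and Aronov [KHA] and Blagojević and Ziegler [BZ] showed that a convex body has a partition into $m$ convex parts with equal volumes and equal values of $\varphi$.

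The question is what survives when two primes are involved. For measures nothing is lost [So]. Akopyan, Avvakumov and Karasev [AAK] equalize one non-additive function for every $m$, and explain why their method does not reach a second one. The generalized Nandakumar–Ramana Rao conjecture [BS, Conjecture 1.2] predicts $d-1$ functions for every $m$.

If $m$ is not a prime power, the equivariant maps that the usual proofs rule out do exist [BZ]. They exist for iterated partitions as well [BS], and even with a target independent of $d$ [AKS]. These results do not produce functions $\varphi$. A component of an equivariant map may depend on the whole partition, whereas $\varphi$ sees one part at a time. For the topological Tverberg problem, Mabillard and Wagner [MW] bridged this gap by a Whitney trick, which works near the critical dimension. In that problem the number of functions that can be equalized still grows linearly, because one can pass to a larger prime power.

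Our main result, Theorem 2.2, says that for partitions there is no growth at all. If $m$ is not a prime power, a number of functions independent of $d$ cannot be equalized. So the conjectured number $d-1$ cannot be replaced by any unbounded function of $d$. This remains true for non-convex and disconnected parts bounded by a fixed number of hyperplanes.

The proof has three steps.

1. Boundedly many functions force the normals of the parts to form congruent systems, whose frames fit together with finite holonomy groups.
2. Every prime factor of $m$ divides the order of one of these groups.
3. If two different primes occur, a splitting theorem allows boundedly many further functions to locate the frames belonging to one of them. The corresponding group is then trivial, a contradiction.

Section 2 contains the statements and Section 3 the splitting theorem. The main theorem is proved in Section 4. Section 5 interprets it in terms of fair division and lists what remains open.

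## 2 A converse to the iterated Borsuk–Ulam theorem

Throughout, $U\subset\mathbb R^d$ is a non-empty open convex set and $\mu$ is the standard Gaussian measure. We count $1$ as a prime power.

**2.1 Definition.**

1. $\mathcal M(U)$ is the space of measurable subsets of $U$ modulo null sets, with the metric $\mu(A\triangle B)$.
2. A set $A\in\mathcal M(U)$ is *$N$-polyhedral* if it is a union of some of the cells into which at most $N$ affine hyperplanes cut $U$. These sets form a subspace $P_N$.
3. Sets $A_1,\dots,A_m$ form a *partition* of $U$ if their indicator functions add up to $1$ almost everywhere. The partition *equalizes* a map $F$ if $F(A_1)=\dots=F(A_m)$.

**2.2 Theorem.** *For every $N$ there is an integer $C(N)$ with the following property. For every $d$ and every $U\subset\mathbb R^d$ there is a continuous map*
$$F\colon\mathcal M(U)\to\mathbb R^{C(N)}$$
*such that, whenever a partition of $U$ into $m$ $N$-polyhedral sets equalizes $F$, the number $m$ is a prime power.*

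**2.3 Remark.** One map $F$ serves for all $m$. Different parts may use different hyperplanes, and their measures are not assumed equal.

For $m,d\ge2$, let $\kappa(m,d)$ be the largest $k$ with the following property. For every convex body $K\subset\mathbb R^d$, every Hausdorff-continuous map from convex bodies to $\mathbb R^k$ is equalized by some partition of $K$ into $m$ convex bodies.

**2.4 Corollary.** *If $m$ is a prime power, then $\kappa(m,d)=d-1$. Otherwise $\kappa(m,d)<C(m-1)$ for all $d$. In the second case, every convex body admits a map to $\mathbb R^{C(m-1)}$ that none of its convex $m$-partitions equalizes.*

*Proof.* For prime powers, $\kappa\ge d-1$ is the theorem of [KHA, BZ] quoted above. The centroid shows that $\kappa<d$.

In a convex partition of $K$, each part is the intersection of $K$ with $m-1$ half-spaces separating it from the other parts. So it is $(m-1)$-polyhedral in $U=\operatorname{int}K$. The map $A\mapsto F(A\cap U)$ is Hausdorff-continuous on convex bodies, and Theorem 2.2 applies. ∎

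**2.5 Remark.** Let $U$ be a ball, let $N=3$, and let $d>C(3)$. Assign to $v\in S^{d-1}$ the common values of $F$ on those partitions of the half-ball with pole $v$ into three $3$-polyhedral sets which equalize $F$. By the case $m=3$ of [KHA, BZ], this correspondence has non-empty values. Yet its Borsuk–Ulam correspondence in the sense of [SSST] is empty, since an antipodal coincidence would give six parts. Thus the output of the theorem for the prime $3$ cannot be used as input for the prime $2$, however large the sphere.

## 3 Zero sets at different primes

Let $Q$ be a finite set of primes. For $q\in Q$, let $X_q$ be a finite simplicial complex with a free simplicial action of $\mathbb Z/q$. The generator of $\mathbb Z/q$ acts on $\mathbb C^2$ by $e^{2\pi i/q}$. Put $X=\bigsqcup_q X_q$, and write $X^{(2)}$ for its $2$-skeleton. The *carrier* of a point is the smallest closed simplex containing it.

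**3.1 Theorem.** *There is a continuous map $h\colon X\to\mathbb C^2$, equivariant on each $X_q$, with the following property. Put $Z=h^{-1}(0)$ and $Z_q=Z\cap X_q$. Then*
$$\bigcup_{p\ne q}Z_p\times Z_q=D_1\cup D_2$$
*for two closed sets $D_1,D_2$, and there are continuous maps $y_k\colon D_k\to X^{(2)}$, $k=1,2$, such that $y_k(z_1,z_2)$ lies in the carrier of $z_k$.*

The sets $Z_q$ may have arbitrarily large dimension. Nevertheless, at each point of the product one of the two coordinates is determined, up to the mesh of $X$, by a point of a two-dimensional complex.

The idea of splitting a space into parts that are small at different primes comes from cohomological dimension theory. Compare Dranishnikov's splitting theorem [Dr] and the Edwards–Walsh complexes [Wa]. We use only the existence of localizations [HMR, Chapter II], in the following form.

> A simply connected countable CW complex $Y$ can be enlarged, by attaching countably many cells of dimension at least two, to a simply connected complex $Y[1/q]$. The inclusion induces $\tilde H_*(Y[1/q])\cong\tilde H_*(Y)\otimes\mathbb Z[1/q]$.

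Homology has integer coefficients. All complexes below are countable, so their products are CW complexes.

*Proof of Theorem 3.1.*

**Step 1: localizing the simplices.** For each simplex $\sigma$ of $X_q$ we define a complex $L(\sigma)$. If $\dim\sigma\le2$, put $L(\sigma)=\sigma$.

Let $\dim\sigma\ge3$, and let $L(\partial\sigma)$ be the union of the $L(\tau)$ over the proper faces $\tau$ of $\sigma$. It arises from $\sigma^{(2)}$ by attaching cells of dimension at least two, so it is simply connected. Put $L(\sigma)=L(\partial\sigma)[1/q]$, using new cells for each $\sigma$. We make this choice for one simplex in each orbit and transport it by the action.

The union $L_q$ of these complexes is a $\mathbb Z/q$-complex containing $X_q^{(2)}$, and $L(\sigma)\cap X_q^{(2)}=\sigma^{(2)}$. Moreover:

* (a) $L(\sigma)$ is simply connected, and $\tilde H_*(L(\sigma))$ is a $\mathbb Z[1/q]$-module;
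* (b) if $\dim\sigma\ge3$, then $H_*(L(\sigma),L(\partial\sigma))$ is a $q$-primary torsion group.

**Step 2: a complex with torsion homology.** Let $G=\mathbb Z/q$ rotate a $q$-gon with countably many loops attached at each vertex. The first homology of this graph is $\mathbb Z\oplus\bigoplus_{\mathbb N}\mathbb Z[G]$. The trivial module $\mathbb Z[1/q]$ is a direct summand of $\mathbb Z[1/q][G]$. By Eilenberg's trick, this homology therefore becomes a free $\mathbb Z[1/q][G]$-module after inverting $q$.

Choose a basis consisting of integral classes, and attach a free orbit of $2$-cells along a loop representing each of them. We obtain a connected free $G$-complex $\Omega$ of dimension two, with $H_2(\Omega)=0$ and with $H_1(\Omega)$ a $q$-primary torsion group. Since $S^3$ is simply connected, there is an equivariant map $\omega\colon\Omega\to S^3\subset\mathbb C^2$.

**Step 3: the map $h$.** By (a) and the Künneth formula, each join $\Omega*L(\sigma)$ is acyclic. It is also simply connected, hence contractible. Induction over the orbits of simplices gives an equivariant map
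$$\Phi\colon X_q\to\Omega*L_q\quad\text{with}\quad\Phi(\sigma)\subset\Omega*L(\sigma)\ \text{ for all }\sigma .$$
On $X_q$, let $h$ be the composition of $\Phi$ with the map $(1-t)o+t\,l\mapsto(1-t)\omega(o)$. Then $Z_q=\Phi^{-1}(L_q)$. So $\Phi$ restricts to a map $\lambda_q\colon Z_q\to L_q$ with $\lambda_q(Z_q\cap\sigma)\subset L(\sigma)$.

**Step 4: the splitting.** Let $p\ne q$, and put
$$M=(X_p^{(2)}\times L_q)\cup(L_p\times X_q^{(2)}).$$
We construct a retraction $\rho\colon L_p\times L_q\to M$ that maps each box $L(\sigma)\times L(\tau)$ into itself, by induction on $\dim\sigma+\dim\tau$.

If one of the two dimensions is at most two, the box lies in $M$. Otherwise $\rho$ is already defined on
$$B=\big(L(\partial\sigma)\times L(\tau)\big)\cup\big(L(\sigma)\times L(\partial\tau)\big),$$
which contains the intersection of the box with $M$. Both $B$ and the box are simply connected. Their relative homology vanishes by (b) and the Künneth formula, because $p\neq q$. By Whitehead's theorem the box retracts onto $B$, and we compose this retraction with $\rho|_B$.

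Now consider $\rho\circ(\lambda_p\times\lambda_q)\colon Z_p\times Z_q\to M$. Within $Z_p\times Z_q$, let $D_1$ be the preimage of $X_p^{(2)}\times L_q$ and $D_2$ the preimage of $L_p\times X_q^{(2)}$. Let $y_k$ be the $k$-th coordinate of this map on $D_k$. If $z_k$ has carrier $\sigma$, then $y_k(z_1,z_2)$ lies in $L(\sigma)\cap X^{(2)}\subset\sigma$. ∎

## 4 Proof of the main result

Fix $N\ge1$ and $U\subset\mathbb R^d$. A quantity is called *bounded* if it has a bound depending only on $N$.

### 4.1 Tests; reduction to tuples of normals

A *test* on a metric space $Y$ is a continuous map from a locally closed subset of $Y$ to some $\mathbb R^e$. Its *size* is $e+2$. Points of $Y$ *agree* on the test if they all lie outside its domain, or all lie inside it and have the same image.

Equalizing the distance to a closed set, as in the next lemma, is the constraint method of Gromov and of Blagojević, Frick and Ziegler [BFZ].

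**4.1 Lemma.**

1. *Given finitely many tests of total size $D$, there is a continuous $f\colon Y\to\mathbb R^D$ such that points with the same value of $f$ agree on all these tests.*
2. *Let a finite group $G$ act on $Y$, and let $f\colon Y\to\mathbb R^D$ be continuous. There is a continuous $\bar f\colon Y/G\to\mathbb R^{D'}$, with $D'$ depending only on $D$ and $|G|$, such that $\bar f(Gy)=\bar f(Gy')$ implies $f(y)=f(gy')$ for some $g\in G$.*

*Proof.* (1) It suffices to treat one test $\psi$, with domain $Y_0\neq\emptyset$. We may assume that its image lies in a ball. Put
$$\delta_1=\operatorname{dist}(\cdot,\overline{Y_0}),\qquad\delta_2=\min\{1,\operatorname{dist}(\cdot,\overline{Y_0}\setminus Y_0)\}.$$
Then $Y_0=\{\delta_1=0,\ \delta_2>0\}$. The map $\delta_2\psi$ extends continuously by zero to $\overline{Y_0}$, and then by Tietze's theorem to $Y$. Let $f$ consist of $\delta_1$, $\delta_2$ and this extension.

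(2) Take the sums $\sum_g\chi(f(gy))$ for all monomials $\chi$ of degree at most $|G|$. By Newton's identities they determine the image of the multiset $\{f(gy)\}_g$ under every linear functional. Hence they determine the multiset. ∎

Put $V=\mathbb R^{d+1}$, and let $\hat U=\{c(z,1): z\in U,\ c>0\}$. This is an open convex cone. We identify subsets of $U$ with the corresponding subcones, and describe hyperplanes by unit normals in $S^d\subset V$.

Let $n=(n_1,\dots,n_j)\in(S^d)^j$, and let $\theta$ be the Heaviside function. For a multilinear polynomial $u(t_1,\dots,t_j)$, define a function on $V$ by
$$u[n](z)=u\big(\theta(n_1\cdot z),\dots,\theta(n_j\cdot z)\big).$$
Equalities between such functions are meant outside finitely many hyperplanes.

For $a\subset\{1,\dots,j\}$ write $t_a=\prod_{l\in a}t_l$. A *signed monomial* on $a$ is obtained from $t_a$ by replacing some factors $t_l$ by $1-t_l$. It equals $\pm t_a$ plus terms of lower degree. It represents the cone on which the numbers $n_l\cdot z$, $l\in a$, have prescribed signs. A sign vector *occurs* for $n$ if its open cone meets $\hat U$.

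**4.2 Proposition.** *For each $j\le N$ there is a family of tests on $(S^d)^j$, of bounded total size, with the following property. Suppose that $n^1,\dots,n^m$ agree on these tests, and that the same sign vectors occur for all of them. If a multilinear integer polynomial $u$ satisfies*
$$\sum_{i=1}^m u[n^i]=1\quad\text{on }\hat U,\tag{1}$$
*then $m$ is a prime power.*

*Proof of Theorem 2.2, assuming Proposition 4.2.* For a fixed Boolean function, the set it defines depends continuously on $n$. So each $P_j$ is compact. Put $P_{-1}=\emptyset$.

Let $A\in P_j\setminus P_{j-1}$. Its $j$ defining hyperplanes are unique: they are those across which $1_A$ jumps on a relatively open subset of $U$. Indeed, any such hyperplane belongs to every defining family. Conversely, a hyperplane without a jump can be deleted from a defining family, because the cells are convex.

Let $Y_j$ be the space of pairs $(A,n)$ such that $A\in P_j\setminus P_{j-1}$ and $A$ is a union of cells of $n$. It is closed in $(P_j\setminus P_{j-1})\times(S^d)^j$, so its projection to $P_j\setminus P_{j-1}$ is a closed map. The fibres are the orbits of the group $G_j$ of signed permutations. Thus $Y_j/G_j=P_j\setminus P_{j-1}$.

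On $Y_j$ take the tests of Proposition 4.2. Add, for each sign vector, the measure of its cell in $U$ and the measure of the part of that cell lying in $A$. Lemma 4.1(1) and (2) turn these into one map on the locally closed set $P_j\setminus P_{j-1}\subset\mathcal M(U)$. Apply Lemma 4.1(1) to these $N+1$ maps. The result is a continuous map $F$ from $\mathcal M(U)$ to a Euclidean space of bounded dimension.

Suppose that a partition $A_1,\dots,A_m\in P_N$ equalizes $F$. Then all parts lie in the same $P_j\setminus P_{j-1}$, and we can choose pairs $(A_i,n^i)\in Y_j$ that agree on all tests. The same sign vectors occur for all $n^i$, and the same ones make up the sets $A_i$. So there is a single sum $u$ of signed monomials with $u[n^i]=1_{A_i}$ on $\hat U$ for all $i$. Now (1) holds, and $m$ is a prime power. ∎

### 4.2 A test for symmetry

Let $V_r$ be the Stiefel manifold of orthonormal $r$-frames in $V$. We regard frames as isometric embeddings $x\colon\mathbb R^r\to V$, so that $O(r)$ acts freely on the right. Distances are measured in the operator norm.

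**4.3 Lemma.** *There are an integer $\nu\ge2$ and continuous maps $h_0\colon V_r\to\mathbb R^{r^2}$, $1\le r\le N$, such that $h_0$ is not constant on any $\nu+1$ distinct points of one $O(r)$-orbit.*

*Proof.* The ordered sets of $\nu+1$ distinct points in a common orbit form a manifold of dimension $\dim V_r+\nu\dim O(r)$. For large $\nu$ this is less than $\nu r^2$, for all $r\le N$.

Consider the polynomial maps to $\mathbb R^{r^2}$ of degree at most $\nu$ in the entries of $x$. By interpolation, being constant on a given set of $\nu+1$ points imposes $\nu r^2$ independent linear conditions on them. So the maps that are constant on some such set form the smooth image of a manifold of smaller dimension. Choose $h_0$ outside this null set. ∎

The number $\nu$ depends on $d$, but it will not affect the total size of the tests. Note that
$$\|g-1\|\ge2\sin(\pi/\nu)\ge4/\nu\quad\text{if }g\in O(r),\ g\ne1\text{ has order at most }\nu.\tag{2}$$

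Put $\ell=2^{N+1}N!$ and $\varepsilon=1/(\ell\nu)$. For each prime $q\le\nu$ let
$$X_q=\bigsqcup_{r=1}^N V_r\times\{g\in O(r): g\text{ has order }q\}.$$
The elements of order $q$ form finitely many conjugacy classes. So $X_q$ is a finite union of closed smooth manifolds, and $(x,g)\mapsto(xg,g)$ generates a free smooth action of $\mathbb Z/q$ on it.

Lift a triangulation of the quotient, chosen so fine that the frames of any two points in the star of one vertex differ by at most $\varepsilon$. Theorem 3.1 now provides $h$, $Z$, $D_k$ and $y_k$. Embed $X^{(2)}$ in $\mathbb R^5$.

For $J\ge1$, let $\mathcal S\subset O(r)^J$ consist of the tuples $\mathbf s$ that generate a non-trivial group $\langle\mathbf s\rangle$ of order at most $\nu$. The free group on $J$ letters has only finitely many normal subgroups of index at most $\nu$. By (2), the tuples whose relations form a given one of these subgroups make up a closed set. So $\mathcal S$ is a finite disjoint union of closed sets.

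On each of these sets, choose two words whose orders in $\langle\mathbf s\rangle$ are the least and the greatest prime factor of $|\langle\mathbf s\rangle|$, respectively. This defines continuous maps $g_1,g_2\colon\mathcal S\to O(r)$ with $g_k(\mathbf s)\in\langle\mathbf s\rangle$.

**4.4 Lemma.** *There is a continuous map $H\colon V_r\times O(r)^J\to\mathbb R^{r^2+9}$ with the following property. Suppose that $H(xs,\mathbf s)=H(x,\mathbf s)$ for every entry $s$ of $\mathbf s$. Then $|\langle\mathbf s\rangle|\le\nu$. If this group is non-trivial, then $(x,g_k(\mathbf s))\in Z$ for $k=1,2$.*

*Proof.* Extend the two maps $(x,\mathbf s)\mapsto h(x,g_k(\mathbf s))$ from $V_r\times\mathcal S$ to $V_r\times O(r)^J$. Let $H_0$ consist of these extensions and $h_0(x)$. Suppressing $\mathbf s$ from the notation, define
$$\delta(x)=\max_s|H_0(xs)-H_0(x)|,\qquad v(x)=\sup_{t\ge0}\ 2^{-t}\max_{s_1,\dots,s_t}\delta(xs_1\cdots s_t),$$
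where $s,s_1,\dots,s_t$ run through the entries of $\mathbf s$. The function $v$ is a uniform limit of continuous functions of $(x,\mathbf s)$, and
$$v(x)=\max\{\delta(x),\ \tfrac12\max_s v(xs)\}.$$
Put $H=(H_0,v)$.

Under the hypothesis, $\delta(x)=0$ and $v(x)=v(x)/2$, so $v(x)=0$. Hence $H_0$ is constant on the whole orbit of $x$ under the monoid generated by $\mathbf s$. By Lemma 4.3 this monoid has at most $\nu$ elements. It is therefore the group $\langle\mathbf s\rangle$.

If the group is non-trivial and $g=g_k(\mathbf s)$, then $h(xg,g)=h(x,g)$. Equivariance gives $h(x,g)=0$. ∎

### 4.3 Frames and holonomy

We now define the tests of Proposition 4.2. Divide $(S^d)^j$ into strata according to which subsets of the $n_l$ are linearly independent. The strata are locally closed, and their number is bounded. We work on each stratum separately.

For $r\ge1$, let $I_r$ be the set of all $\alpha$ consisting of an independent $r$-element index set $a(\alpha)$, an ordering of it, and $r$ signs. Then $2|I_r|\le\ell$. Apply the Gram–Schmidt process to the vectors $n_l$, $l\in a(\alpha)$, in the given order, and multiply the results by the given signs. This yields a frame $x_\alpha(n)\in V_r$, continuous in $n$. The frames $x_\alpha(n)$ with $a(\alpha)=a$ are called the *frames of $(n,a)$*.

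If $a(\alpha)=a(\beta)$, then
$$x_\beta(n)=x_\alpha(n)\,s_{\alpha\beta}(n)$$
for a unique $s_{\alpha\beta}(n)\in O(r)$. This element depends only on the Gram matrix of $n$.

Let $W_r$ be the set of formal words of length at most $\ell$ in the symbols $s_{\alpha\beta}$, including the empty word. A word $w$ has a value $w(n)\in O(r)$. A non-empty subset $S\subset W_r$ gives a tuple $S(n)\in O(r)^{|S|}$.

On each stratum we take the following tests.

* **(T1)** The Gram matrix of $n$.
* **(T2)** The value $H\big(x_\alpha(n)w(n),S(n)\big)$, for all $r$, all $\alpha\in I_r$, all $w\in W_r$ and all non-empty $S\subset W_r$.
* **(T3)** The value $y_k(z(n),z'(n))$, for $k=1,2$, where
$$z(n)=\big(x_\alpha(n),g_1(S(n))\big),\qquad z'(n)=\big(x_\beta(n),g_2(S'(n))\big).$$
Here $\alpha\in I_r$, $\beta\in I_{r'}$ and the non-empty sets $S\subset W_r$, $S'\subset W_{r'}$ are arbitrary. The domain of this test is the closed subset of the stratum on which $z(n)$ and $z'(n)$ are defined and $(z(n),z'(n))\in D_k$.

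The total size of these tests is bounded.

From now on let $n^1,\dots,n^m$ and $u$ be as in Proposition 4.2. The tuples lie in one stratum. By (T1) there are $T_i\in O(V)$ with $T_in^1=n^i$. In particular, the values of words do not depend on $i$, and we omit $n^i$ from them.

Form a graph on $I_r$ with two kinds of edges from $\alpha$ to $\beta$:

* if $a(\alpha)=a(\beta)$, an edge labelled $s_{\alpha\beta}$;
* if $x_\alpha(n^i)=x_\beta(n^{i'})$ for some $i,i'$, an edge labelled $1$.

Reversing an edge inverts its label. The products of labels along closed paths at $\alpha$ form a subgroup $\Gamma_\alpha\subset O(r)$, the *holonomy group* at $\alpha$. Vertices in the same component have conjugate groups.

Let $S_\alpha\subset W_r$ be the set of words read along closed paths at $\alpha$ of length at most $\ell$. A spanning tree shows that their values generate $\Gamma_\alpha$.

**4.5 Lemma.** *Each $\Gamma_\alpha$ has order at most $\nu$. If it is non-trivial, then $(x_\alpha(n^1),g_k(S_\alpha))\in Z$ for $k=1,2$.*

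*Proof.* For $\beta\in I_r$ and $w\in W_r$ put $\Lambda_\beta(w)=H(x_\beta(n^i)w,S_\alpha)$. By (T2) this is independent of $i$.

Consider an edge from $\beta$ to $\gamma$ with label $s$, and a word $w$ of length less than $\ell$. Then $\Lambda_\beta(sw)=\Lambda_\gamma(w)$. For an edge of the first kind this follows from $x_\beta s=x_\gamma$. For an edge of the second kind it follows from independence of $i$.

Applying this along a closed path gives $\Lambda_\alpha(w)=\Lambda_\alpha(1)$ for every $w\in S_\alpha$. Now use Lemma 4.4 with $x=x_\alpha(n^1)$. ∎

### 4.4 Holonomy detects the prime factors of $m$

We shall lower the degree of $u$ while preserving (1). The filtration by degree is that of Varchenko and Gelfand [VG]. The jumps below are versions of Hadwiger's flag functionals. Flipping cones towards a generic vector is the device of Lawrence [La] and Varchenko.

Let $f$ be a function on a Euclidean space that is constant on the cells of a finite arrangement of linear hyperplanes. For a unit vector $e$, its *jump* is the function
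$$\partial_ef(z)=\lim_{\eta\downarrow0}\big(f(z+\eta e)-f(z-\eta e)\big),$$
defined for generic $z\in e^\perp$. It is a function of the same kind on $e^\perp$. For a frame $x=(e_1,\dots,e_r)$ put $\partial_x=\partial_{e_r}\cdots\partial_{e_1}$.

A product of Heaviside functions has zero jump along $e$ unless one of its normals is parallel to $e$. In that case the jump is a multiple of the product of the remaining factors, restricted to $e^\perp$. Iterating, we obtain:

* **(J1)** $\partial_x(u[n])=0$ if $\deg u<r$.
* **(J2)** If $a$ is an independent $r$-element set and $\partial_x(t_a[n])\ne0$, then $x$ is a frame of $(n,a)$.

**4.6 Lemma.** *Let $E\subset V$ be an $r$-dimensional subspace, $r\ge1$, and let $B\subset E\setminus\{0\}$ be finite. Let $\xi\in E$ lie in no proper subspace of $E$ spanned by a subset of $B$. Suppose that $f\ne0$ is constant on the cells of the hyperplanes normal to $B$, and vanishes on $\{z:\xi\cdot z<0\}$. Then $\partial_xf$ is a non-zero constant for some frame $x$ of $E$.*

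*Proof.* Suppose that $t<r$ and that we have chosen $e_1,\dots,e_t$ such that their span is spanned by elements of $B$ and $f_t=\partial_{e_t}\cdots\partial_{e_1}f\ne0$. The function $f_t$ vanishes on the part of $\{e_1,\dots,e_t\}^\perp$ where $\xi\cdot z<0$. That part is non-empty and relatively open, because $\xi$ is not in the span of $e_1,\dots,e_t$.

So $f_t$ is not constant, and it jumps across the trace of one of the hyperplanes. Let $e_{t+1}$ be a unit normal of this trace within $\{e_1,\dots,e_t\}^\perp$. After $r$ steps the frame spans $E$. The resulting non-zero function on $E^\perp$ is constant, since $f$ is invariant under translations in $E^\perp$. ∎

**4.7 Lemma.** *Every prime factor of $m$ divides the order of some $\Gamma_\alpha$.*

*Proof.* Suppose that the prime $q$ divides none of these orders. Let $R$ be the ring of rational numbers with denominator prime to $q$. We show that if (1) has a multilinear solution $u$ over $R$ of degree at most $r$, where $1\le r\le j$, then it has one of degree less than $r$. In the end $u$ is a constant in $R$ with $mu=1$, so $q\nmid m$.

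**Removing monomials.** Call an $r$-element index set $a$ *full* if all $2^r$ sign patterns on $a$ occur in $\hat U$. By hypothesis this does not depend on $i$.

If $a$ is not full, some signed monomial on $a$ vanishes on $\hat U$ for every $n^i$. We can then replace $t_a$ by terms of lower degree. So we may assume that
$$u=u'+\sum_{a\text{ full}}c_at_a,\qquad\deg u'<r.$$

If $a$ is full, the image of $\hat U$ under $z\mapsto(n^i_l\cdot z)_{l\in a}$ is convex and meets all open orthants. It therefore contains the origin in its interior. Hence $a$ is independent, and the span $E^i_a$ of the $n^i_l$, $l\in a$, satisfies
$$(E^i_a)^\perp\cap\hat U\ne\emptyset.\tag{3}$$

**Choosing directions.** In each component of the graph on $I_r$, fix a vertex $\alpha_0$ and a vector $\xi_0\in\mathbb R^r$. For $\alpha$ in that component, let $O_\alpha$ be the set of vectors $w^{-1}\xi_0$, where $w$ runs through the products along paths from $\alpha_0$ to $\alpha$.

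These products form a coset of $\Gamma_{\alpha_0}$. So $|O_\alpha|$ divides $|\Gamma_{\alpha_0}|$ and is prime to $q$. An edge from $\alpha$ to $\beta$ with label $s$ gives $O_\beta=s^{-1}O_\alpha$. Consequently the set
$$\Xi^i_a=x_\alpha(n^i)\,O_\alpha\subset E^i_a,\qquad a(\alpha)=a,$$
does not depend on the choice of $\alpha$. It has two further properties:

* $\Xi^i_a=T_i\,\Xi^1_a$;
* $\Xi^i_a=\Xi^{i'}_b$ whenever $(n^i,a)$ and $(n^{i'},b)$ have a common frame.

Choose the vectors $\xi_0$ so that no element of any $\Xi^i_a$ lies in a proper subspace of $E^i_a$ spanned by some of the vectors $n^{i'}_l$. This excludes only finitely many proper subspaces for each $\xi_0$.

**Flipping.** For $\xi\in\Xi^i_a$, there is a unique choice of signs for which $\xi$ is a positive combination of the vectors $\pm n^i_l$, $l\in a$. Let $t^\xi_{i,a}$ be the corresponding signed monomial, multiplied by $\pm1$ so that its top term is $t_a$. Then $t^\xi_{i,a}[n^i]$ vanishes where $\xi\cdot z<0$.

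The average
$$\bar t_a=\frac1{|\Xi^i_a|}\sum_{\xi\in\Xi^i_a}t^\xi_{i,a}$$
has coefficients in $R$ and top term $t_a$. It is independent of $i$, because $\Xi^i_a=T_i\Xi^1_a$. Thus $u-\sum_ac_a\bar t_a$ has degree less than $r$. It remains to prove that
$$\sum_i\sum_{a\text{ full}}c_a\bar t_a[n^i]=0.\tag{4}$$

Consider the equivalence relation on the pairs $(i,a)$, with $a$ full, generated by having a common frame. All pairs in a class $\mathcal K$ have the same span $E$ and the same set $\Xi$. For $\xi\in\Xi$ put
$$f=\sum_{(i,a)\in\mathcal K}c_a\,t^\xi_{i,a}[n^i].$$
We claim that $f=0$. Averaging over $\xi$ and summing over $\mathcal K$ then gives (4).

If $f\ne0$, Lemma 4.6 provides a frame $x$ of $E$ for which $\partial_xf$ is a non-zero constant. By (J1),
$$\partial_xf=\sum_{(i,a)\in\mathcal K}c_a\,\partial_x(t_a[n^i]).$$
By (J2), $x$ is a frame of some pair in $\mathcal K$. Hence it is a frame of no pair outside $\mathcal K$. Using (J1) and (J2) once more,
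$$\partial_xf=\partial_x\sum_iu[n^i].$$
By (1), the right side vanishes on $E^\perp\cap\hat U$. By (3), this is a non-empty open subset of $E^\perp$. This contradiction proves the claim. ∎

### 4.5 Two primes cannot occur: proof of Proposition 4.2

Suppose that $m$ is not a prime power. Let $p$ be the least and $q$ the greatest prime dividing the order of any holonomy group. By Lemma 4.7 these primes exist and $p\ne q$. Choose components $\mathcal C_1$ and $\mathcal C_2$ of our graphs whose holonomy groups have orders divisible by $p$ and by $q$, respectively.

Call a vertex $\alpha$ *located* if
$$\|x_\alpha(n^i)-x_\alpha(n^1)\|\le\varepsilon\quad\text{for all }i.$$

Let $\alpha\in\mathcal C_1$ and $\beta\in\mathcal C_2$. We claim that at least one of them is located. Consider the tests (T3) for $\alpha,\beta,S_\alpha,S_\beta$. The element $g_1(S_\alpha)$ has order $p$, and $g_2(S_\beta)$ has order $q$. By Lemma 4.5,
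$$(z(n^1),z'(n^1))\in Z_p\times Z_q\subset D_1\cup D_2 .$$

Suppose that this point lies in $D_1$. Since the tuples agree on (T3), all points $(z(n^i),z'(n^i))$ lie in $D_1$ and have the same value of $y_1$. The carriers of the points $z(n^i)$ all contain this value, so they have a common vertex. By the choice of the triangulation, $\alpha$ is located. In the case of $D_2$, the same argument shows that $\beta$ is located. This proves the claim.

It follows that in one of the two components every vertex is located. Take a vertex $\alpha$ of that component, and a closed path at $\alpha$ of length at most $\ell$, with product $w$. For each edge of the path, from $\beta$ to $\gamma$ with label $s$, we have
$$\|x_\beta(n^1)s-x_\gamma(n^1)\|\le2\varepsilon .$$
Indeed, the left side is zero for an edge of the first kind. For an edge of the second kind, use that $\beta$ and $\gamma$ are both located. Adding these estimates gives
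$$\|w-1\|=\|x_\alpha(n^1)w-x_\alpha(n^1)\|\le2\ell\varepsilon=2/\nu .$$

By Lemma 4.5, $w$ has order at most $\nu$, so $w=1$ by (2). Such elements generate $\Gamma_\alpha$, which is therefore trivial. But its order is divisible by $p$ or by $q$. This contradiction proves Proposition 4.2, and with it Theorem 2.2. ∎

## 5 Relations to fair division

In consensus division, a cake is to be cut into $m$ shares that every member of a committee regards as equally valuable. For additive valuations on an interval this is Alon's necklace theorem [Al]. It holds for all $m$, by iteration over the prime factors of $m$. For non-additive valuations that iteration breaks down; see the discussion in [DF].

A higher-dimensional cake gives each straight cut more freedom. If $m$ is a prime power, convex shares suffice for a committee of $d-1$ members with arbitrary continuous valuations. For other $m$, Theorem 2.2 shows that this freedom does not help beyond a fixed committee size, even for well-behaved valuations.

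**5.1 Corollary.** *Let $m$ not be a prime power. For every $N$, $d$ and $U\subset\mathbb R^d$ there are $\eta>0$ and $C(N)+1$ monotone Lipschitz valuations on $\mathcal M(U)$, with value $0$ on $\emptyset$ and $1$ on $U$, having the following property. In every partition of $U$ into $m$ $N$-polyhedral shares, some valuation differs by at least $\eta$ on two shares.*

*Proof.* These partitions form a compact subset of $P_N^m$, and none of them equalizes $F$. The same is true for any map sufficiently close to $F$ on $P_N$.

Choose such a map $F'$ that is Lipschitz on $\mathcal M(U)$. For example, take
$$F'_t(A)=\min_{B\in P_N}\big(F_t(B)+c\,\mu(A\triangle B)\big)$$
with $c$ large. The functions $\mu$ and $2c\mu+F'_t-F'_t(\emptyset)$, $1\le t\le C(N)$, are monotone and Lipschitz. They vanish on $\emptyset$ and are positive on $U$, so they can be normalized.

A partition equalizing all of them would equalize $F'$. Compactness now gives $\eta$. ∎

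The value of $C(N)$ given by our proof is very large, and we have not tried to reduce it. In particular, Corollary 2.4 says nothing about small dimensions, such as two functions in $\mathbb R^3$. We do not know whether $C(N)$ can be taken independent of $N$. Nor do we know whether $\kappa(m,d)=1$ for every $m$ that is not a prime power, which would make the theorem of [AAK] optimal.

## References

[AAK] A. Akopyan, S. Avvakumov, R. Karasev, *Convex fair partitions into an arbitrary number of pieces*, arXiv:1804.03057.

[AKS] S. Avvakumov, R. Karasev, A. Skopenkov, *Stronger counterexamples to the topological Tverberg conjecture*, arXiv:1908.08731.

[Al] N. Alon, *Splitting necklaces*, Adv. Math. 63 (1987).

[BFZ] P. V. M. Blagojević, F. Frick, G. M. Ziegler, *Tverberg plus constraints*, Bull. London Math. Soc. 46 (2014).

[BS] P. V. M. Blagojević, N. Sadovek, *Convex equipartitions inspired by the little cubes operad*, arXiv:2305.10711.

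[BZ] P. V. M. Blagojević, G. M. Ziegler, *Convex equipartitions via equivariant obstruction theory*, Israel J. Math. 200 (2014).

[DF] M. Dupré la Tour, K. Fujii, *Discrepancy and fair division for non-additive valuations*, arXiv:2509.16802.

[Dr] A. N. Dranishnikov, *On the mapping intersection problem*, Pacific J. Math. 173 (1996).

[Gr] M. Gromov, *Isoperimetry of waists and concentration of maps*, Geom. Funct. Anal. 13 (2003).

[HMR] P. Hilton, G. Mislin, J. Roitberg, *Localization of Nilpotent Groups and Spaces*, North-Holland, 1975.

[KHA] R. Karasev, A. Hubard, B. Aronov, *Convex equipartitions: the spicy chicken theorem*, Geom. Dedicata 170 (2014).

[La] J. Lawrence, *Polytope volume computation*, Math. Comp. 57 (1991).

[MW] I. Mabillard, U. Wagner, *Eliminating higher-multiplicity intersections, I. A Whitney trick for Tverberg-type problems*, arXiv:1508.02349.

[So] P. Soberón, *Balanced convex partitions of measures in $\mathbb R^d$*, Mathematika 58 (2012).

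[SSST] T. Schick, R. S. Simon, S. Spież, H. Toruńczyk, *A parameterized version of the Borsuk–Ulam theorem*, arXiv:0709.1774.

[VG] A. N. Varchenko, I. M. Gelfand, *Heaviside functions of a configuration of hyperplanes*, Funct. Anal. Appl. 21 (1987).

[Wa] J. J. Walsh, *Dimension, cohomological dimension, and cell-like mappings*, Lecture Notes in Math. 870, Springer, 1981.
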